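\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Rigidity and flexibility of compressible shear flows]{Rigidity and flexibility of shear flows for two dimensional steady compressible fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In this paper we determine when the Liouville theorem of Hamel and Nadirashvili holds for an ideal gas. A steady flow in the plane, a half-plane or a strip, with bounded pressure and Mach number between a positive constant and one, is a shear flow. In contrast, every smooth stagnation-free shear flow in a strip which reaches the speed of sound is a $C^\infty$ limit of shock-free periodic flows which are not shear flows. Any number of sonic lines is allowed. As a consequence, the two dimensional isentropic Euler equations have smooth sound waves of permanent form arbitrarily close to rest.
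\end{abstract}
\maketitle

\section{Introduction}
In this paper we deal with the steady planar motion of an ideal polytropic gas, which obeys
\begin{equation}\label{euler}
\left\lbrace
\begin{array}{ll}
\dv(\rho u)=0, & \mbox{in } D,\\
\rho\, u\cdot\nabla u+\nabla p=0, & \mbox{in } D,\\
u\cdot\nabla(p\rho^{-\gamma})=0, & \mbox{in } D,\\
u\cdot n=0, & \mbox{on } \partial D.
\end{array}\right.
\end{equation}
Here $\rho>0$ is the density, $u$ the velocity, $p>0$ the pressure and $\gamma>1$ is fixed. The domain $D$ is the plane, the half-plane $\R\times(0,\infty)$ or the strip $\R\times(0,1)$. The Mach number and the Bernoulli function are
\begin{equation}\label{mach}
M=\Big(\frac{\rho|u|^2}{\gamma p}\Big)^{1/2},\qquad B=\frac{|u|^2}{2}+\frac{\gamma p}{(\gamma-1)\rho},
\end{equation}
and $B$ is constant on each streamline. The simplest solutions are the \emph{shear flows}, which up to a rotation are given by
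\begin{equation}\label{shear}
\rho=R(y),\qquad u=(U(y),0),\qquad p=p_0=\mbox{const}.
\end{equation}

For incompressible fluids, Hamel and Nadirashvili \cite{HN1,HN2} proved that a steady flow in any of these domains, with speed between two positive constants, is a shear flow. Our aim is to decide whether this remains true for a gas. The answer is summarized in Table \ref{table}.

\begin{table}[h]
\centering\small
\begin{tabular}{l|l|l}
\textit{Flows without stagnation} & \textit{Conclusion} & \textit{Reference}\\ \hline\hline
any flow with $M\le1$ & it is a shear flow & Theorem \ref{th:rigid}\\
shear flow with $\max M<1$ & all nearby flows are shear flows & Theorem \ref{th:class}\\
shear flow with $\max M\ge1$ & $C^\infty$ limit of non-shear flows & Theorem \ref{th:flex}
\end{tabular}
\medskip
\caption{Rigidity and flexibility according to the Mach number}\label{table}
\end{table}

The question has a second reading. After a Galilean transformation, a periodic steady flow near a uniform supersonic stream becomes a sound wave which travels through an almost quiescent gas and never steepens. Plane waves of this kind do not exist \cite{Ray}, and in one dimension every smooth nonconstant periodic isentropic wave of small amplitude breaks down \cite{Lax}. We will see that in two dimensions an arbitrarily small vorticity can prevent this.

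\subsection*{Previous results}
The theorems of \cite{HN1,HN2} have been sharpened in \cite{GXX,GWXY}, and Gui, Li, Xie and Xu \cite{GLXX} found a new proof based on an elliptic equation for the pressure. Non-shear incompressible flows near shear flows were constructed in \cite{LZ,CEW}, in situations where the shear flow has stagnation points.

For gases with vorticity, subsonic flows in infinite and periodic nozzles have been studied by writing $B$ as a function of the stream function \cite{XX,CX}. Beyond the speed of sound, smooth solutions are much harder to find. Morawetz \cite{Mor} showed that smooth transonic flows past profiles do not persist under general changes of the profile. Weng, Xin and Yuan \cite{WXY} obtained smooth rotational transonic flows in an annulus, which the gas enters through one circle and leaves through the other. Those flows are driven by boundary data. In our problem there is no forcing, and characteristics are reflected infinitely many times.

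The idea that a stratified medium can stop the formation of shocks comes from the one dimensional time dependent theory. Periodic solutions of a weakly nonlinear model were found in \cite{MRS,Pego}, and waves travelling along the layers of a stratified medium were observed numerically in \cite{KQ}. The work closest to ours is that of Temple and Young \cite{TY} on time periodic solutions of the one dimensional Euler equations, in which a nonconstant entropy profile detunes the harmonics of a linear mode. We use a velocity profile for the same purpose, and in purely supersonic flow our equation has the same structure as theirs, with $x$ as time. We do not use their results. Our flows may be isentropic, and our equation may change type along unknown sonic lines. We are not aware of an earlier counterexample to the compressible version of \cite{HN1,HN2}.

\subsection*{Main results and key ideas}
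When $M\le1$ the pressure solves a degenerate elliptic equation, and rigidity follows from a short argument in the spirit of \cite{GLXX}. The main result is the flexibility statement, Theorem \ref{th:flex}.

Since $B$ and $p\rho^{-\gamma}$ are transported, we prescribe them on each streamline. This turns \eqref{euler} into a scalar variational equation of mixed type, whose only coefficient is the Mach profile of the shear flow. We bifurcate from a linear mode of this equation. The linearized operator has small divisors and its inverse gains no derivatives, while the equation is quasilinear. We must therefore invert it at all nearby states.

In each supersonic band the reflected characteristics define a circle map, as in John's study \cite{John} of the Dirichlet problem for the wave equation. We spend one parameter of the Mach profile per band to keep this map conjugate to a fixed rotation. A change of variables then restores the unperturbed principal part on the closed bands. This step is a global version of Cibrario's normal form \cite{Cib}. Straightening the principal part is also a familiar device for water waves \cite{IPT}. The remaining error consists of a potential, a Robin coefficient and a second order term which lives in the subsonic region and is flat at the sonic lines. A Neumann series absorbs all three, because we choose quadratic irrationals as rotation numbers. For semilinear wave equations, this use of badly approximable numbers goes back to \cite{McK,Bam}.

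\subsection*{Notation}
We write $\T=\R/2\pi\Z$ and $\Omega=\T\times[0,1]$, with coordinates $(t,s)$. For functions on $\Omega$, even and odd refer to $t$ unless we say otherwise. The $C^n$ norm is $|\cdot|_n$. We use the notions of tame space and smooth tame map of Hamilton \cite{Ham}, together with the following facts.
\begin{itemize}
\item[(H1)] The spaces $\R^n$, $C^\infty(\T)$, $C^\infty(\Omega)$, their products and their tame direct summands are tame. Nonlinear differential operators, composition, inversion of diffeomorphisms and solution maps of ordinary differential equations with parameters are smooth tame \cite[Part II]{Ham}. So is Seeley's linear extension operator \cite{See}.
\item[(H2)] If a smooth tame family of linear maps is invertible, and the family of inverses is continuous and obeys tame estimates, then the family of inverses is smooth tame \cite[Theorem II.3.1.1]{Ham}.
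\item[(H3)] (Nash--Moser) Suppose that the derivative of a smooth tame map between tame spaces is invertible on an open set, with a smooth tame family of inverses. Then the map is locally invertible there, with smooth tame local inverses \cite[Theorem III.1.1.1]{Ham}.
\end{itemize}

\subsection*{Plan of the paper}
Section \ref{S:2} treats the case $M\le1$. Section \ref{S:3} contains the construction of periodic supersonic and transonic flows. Section \ref{S:4} combines the two results and restates the construction for the time dependent isentropic equations.

\section{The pressure approach}\label{S:2}
\begin{theorem}\label{th:rigid}
Let $(\rho,u,p)\in C^1(\overline D)$ solve \eqref{euler}, with $\sup p<\infty$ and $0<\inf M\le\sup M\le1$. Then it is a shear flow.
\end{theorem}
\begin{proof}
Write $u=qe$ with $q>0$ and $e=(\cos\theta,\sin\theta)$. The function $\theta\in C^1(\overline D)$ is constant on each boundary line. Let $\partial_e,\partial_\perp$ be the derivatives along $e$ and $e^\perp=(-\sin\theta,\cos\theta)$. Then \eqref{euler} gives
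\[
\rho q\,\partial_eq=-\partial_ep,\qquad \rho q^2\partial_e\theta=-\partial_\perp p,\qquad \partial_eq+q\,\partial_\perp\theta=-\frac{q\,\partial_ep}{\gamma p}.
\]
Eliminating $\partial_eq$ we find
\begin{equation}\label{angle}
(\partial_y\theta,-\partial_x\theta)=\mathcal A\nabla\log p,\qquad \mathcal A=\frac{(1-M^2)\,e\otimes e+e^\perp\otimes e^\perp}{\gamma M^2}.
\end{equation}
The matrix $\mathcal A$ is symmetric, nonnegative and bounded. The left hand side of \eqref{angle} is weakly divergence free and tangent to $\partial D$. Hence $w=1+\log(\sup p/p)\ge1$ satisfies $\int_D\mathcal A\nabla w\cdot\nabla(\zeta^2/w)=0$ for every compactly supported Lipschitz function $\zeta$ on $\R^2$. By the Cauchy--Schwarz inequality,
\[
\int_D\zeta^2w^{-2}\,\mathcal A\nabla w\cdot\nabla w\le C\int_D|\nabla\zeta|^2 .
\]
Take $\zeta$ equal to $1$ on the disc of radius $L$, to $0$ outside the disc of radius $L^2$, and logarithmic in between. The right hand side is $O(1/\log L)$. Therefore $\mathcal A\nabla p=0$, which means that $\theta$ is constant, $\partial_\perp p=0$ and $(1-M^2)\partial_ep=0$.

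If $\partial_ep\ne0$ at some point, then $M=1$ on a segment of the streamline through it. This is impossible: $B$ and $p\rho^{-\gamma}$ are constant on that segment, so $M$ is a strictly decreasing function of $p$ there. Thus $p$ is constant, and then $\rho$ and $q$ are constant on each streamline.
\end{proof}

\section{The Nash--Moser method}\label{S:3}
\subsection{Shear flows which reach the speed of sound}
This section is devoted to the following result.

\begin{theorem}\label{th:flex}
Let $D=\R\times(0,1)$. Consider a shear flow \eqref{shear} with positive $R,U\in C^\infty([0,1])$ and $\max M\ge1$. For every $n\in\mathbb N$ and $\delta>0$ there is a solution $(\rho,u,p)\in C^\infty(\overline D)$ of \eqref{euler}, periodic in $x$, such that $u\cdot\nabla p\not\equiv0$ and
\begin{equation}\label{close}
|\rho-R|_n+|u-(U,0)|_n+|p-p_0|_n<\delta .
\end{equation}
If $R$ is constant, then $p\rho^{-\gamma}\equiv p_0R^{-\gamma}$. If $R$ and $U$ extend to smooth, even, $2$-periodic functions of $y$, then the solution extends by reflection to a smooth doubly periodic solution in $\R^2$.
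\end{theorem}

\begin{remark}
The period is produced by the proof and cannot be prescribed. The solutions lie on smooth curves which bifurcate from shear flows close to the given one. We do not claim that such a curve issues from the given flow itself.
\end{remark}

\begin{remark}
If $\min M<1<\max M$ and $\delta$ is small, the solutions are transonic and contain no shocks.
\end{remark}

We first reduce \eqref{euler} to a scalar equation. A \emph{profile} is a positive function $P\in C^\infty([0,1])$, which stands for $M^{-2}$. We keep $R$ and $p_0$ fixed and associate with $P$ the velocity $U_P=(\gamma p_0/(RP))^{1/2}$. For small $\xi\in\R^2$ set
\[
r=(1-\gamma\xi_1)^{1/\gamma},\qquad \mathfrak u=\Big(1+\frac{2P}{\gamma-1}(1-r^{\gamma-1})-P^2\xi_2^2\Big)^{1/2},\qquad G=\frac{\mathfrak u}{P}.
\]
The derivatives of $G$ with respect to $\xi_1,\xi_2$ are $G_1=1/(r\mathfrak u)$ and $G_2=-P\xi_2/\mathfrak u$. Given $k>0$ and a small $\chi\in C^\infty(\Omega)$, we evaluate these functions at $P=P(s)$ and $\xi=(k\chi_t,\chi_s)$, and define
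\begin{equation}\label{scalar}
\mathcal P(\chi,P)=\big(k\,\partial_tG_1+\partial_sG_2,\ G_2|_{\partial\Omega}\big).
\end{equation}

\begin{lemma}\label{lem:reduce}
Let $\chi$ be small in $C^1$ and $\mathcal P(\chi,P)=0$. Put $t=kx$ and $Y(x,s)=\int_0^sG_1\,ds'$. Then $Y(x,1)$ is a constant $H$, and the formulas
\begin{equation}\label{flow}
\rho=R(s)\,r,\qquad p=p_0(1-\gamma k\chi_t),\qquad u=U_P(s)\,(\mathfrak u,P\chi_s)\qquad\mbox{at }(x,Y(x,s))
\end{equation}
define a smooth solution of \eqref{euler} in $\R\times[0,H]$.
\end{lemma}
\begin{proof}
We have $Y_s=G_1>0$ and $Y_x=-G_2=u_2/u_1$, and the latter vanishes for $s=0,1$. Thus the curves $s=\mathrm{const}$ are streamlines and the walls are straight. Since $\rho u_1Y_s=RU_P$, the function $\int_0^sRU_P$ is a stream function for $\rho u$. By construction $p\rho^{-\gamma}$ and $B$ depend on $s$ alone, which implies $u\cdot(\rho u\cdot\nabla u+\nabla p)=0$. As $u_1\ne0$, it remains to check the vertical momentum equation:
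\[
Y_s(\rho u\cdot\nabla u_2+\partial_yp)=k\,(RU_P^2P-\gamma p_0)\,\chi_{ts}=0.\qedhere
\]
\end{proof}

The map $\mathcal P(\cdot,P)$ vanishes at $0$ and sends odd functions to odd functions. Its derivative at $\chi$ is
\begin{equation}\label{lin}
\mathcal L_Ag=\big(\dv(A\nabla g),\ (A\nabla g)_2|_{\partial\Omega}\big),\qquad A=A(\chi,P)=\begin{pmatrix}k^2G_{11}&kG_{12}\\ kG_{12}&G_{22}\end{pmatrix}.
\end{equation}
For odd $\chi$ the matrix $A$ is \emph{reversible}, by which we mean that $A^{11},A^{22}$ are even and $A^{12}$ is odd. At $\chi=0$,
\[
A(0,P)=\operatorname{diag}\big(k^2(1-P),\,-P\big).
\]
On the Fourier mode $e^{ijt}$ this gives the Neumann problem for
\[
H_\kappa g=-(Pg')'-\kappa^2(1-P)g,\qquad \kappa=|j|k,
\]
with bilinear form $h_\kappa(g,v)=\int_0^1\big(Pg'v'-\kappa^2(1-P)gv\big)\,ds$ on $H^1(0,1)$. We call $\kappa>0$ an \emph{eigenvalue} if this problem has a nontrivial kernel. The kernel is then one dimensional.

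\subsection{The building blocks: the profile, the normal form and the model problem}

\subsubsection{The Sturm--Liouville problem and the choice of the profile}
We say that $P$ is \emph{regular} if $\min P<1$, $P(0)\ne1$, $P(1)\ne1$, and $P'\ne0$ wherever $P=1$. In that case $\{P\le1\}$ is a union of disjoint closed intervals $I_1,\dots,I_N$, which we call \emph{bands}. Each end of a band is either a wall or a sonic point. We write $d(s)$ for the distance from $s$ to the bands. Outside the bands $P-1\ge c\,d$ with $c>0$.

On a band $I=[s_-,s_+]$ put
\[
\beta=\sqrt{\frac{1-P}{P}},\qquad \sigma(s)=\int_{s_-}^s\beta,\qquad T=\sigma(s_+),\qquad m=\sqrt{P(1-P)} .
\]
Let $\nu_\pm=0$ if $s_\pm$ is a wall and $\nu_\pm=1/4$ otherwise. Inside the band, the substitution $y=\sqrt m\,g$ turns $H_\kappa g=0$ into $y_{\sigma\sigma}+(\kappa^2-\mathcal V)y=0$, where $\mathcal V=(\sqrt m)_{\sigma\sigma}/\sqrt m$. The classical Liouville--Green and Airy expansions \cite[Ch.~10, \S3 and Ch.~11, \S\S3, 7]{Olv} provide, for large $\kappa$, real solutions $g_\pm$ of $H_\kappa g=0$ with the following properties.
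\begin{itemize}
\item[(W1)] Locally uniformly in $(s_-,s_+)$, the functions $y_\pm=\sqrt m\,g_\pm$ satisfy $y_\pm=\cos\Phi_\pm+O(\kappa^{-2})$ and $\partial_\sigma y_\pm=\pm\kappa\sin\Phi_\pm+O(\kappa^{-1})$, where
\[
\Phi_-=\kappa\sigma-\pi\nu_-+b_-(s)/\kappa,\qquad \Phi_+=\kappa(T-\sigma)-\pi\nu_++b_+(s)/\kappa .
\]
Here $\partial_\sigma b_\pm=\pm\mathcal V/2$, and $b_\pm(s)$ depends only on the values of $P$ between $s_\pm$ and $s$.
\item[(W2)] On $I^\kappa=\{s\in[0,1]:\operatorname{dist}(s,I)\le\kappa^{-2/3}\}$ we have
\[
|g_\pm|+\kappa^{-1}|g_\pm'|\le C\big(\kappa^{-2/3}+|1-P|\big)^{-1/4}.
\]
\item[(W3)] If $s_\pm$ is a wall, then $g_\pm'(s_\pm)=0$. Otherwise, on a fixed interval on the subsonic side of $s_\pm$,
\[
|g_\pm|+\kappa^{-1}|g_\pm'|\le C\kappa^{1/6}\exp(-c\kappa d^{3/2}).
\]
\end{itemize}
At a sonic end $s_\pm$, the solution $g_\pm$ is the one modelled on $\kappa^{1/6}\mathrm{Ai}$. If the opposite end is sonic, $g_\pm$ is a combination with bounded coefficients of the solutions modelled there on $\kappa^{1/6}\mathrm{Ai}$ and $\kappa^{1/6}\mathrm{Bi}$, which gives (W2).

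The sum $b=b_-+b_+$ is a constant. With $\nu=\nu_-+\nu_+$, (W1) yields
\begin{equation}\label{wronsk}
W(\kappa):=P(g_-g_+'-g_-'g_+)=\kappa\sin(\kappa T-\pi\nu+b/\kappa)+O(\kappa^{-1}).
\end{equation}
We denote by $T_i,b_i$ the constants of the band $I_i$, and consider the condition
\begin{equation}\label{arith}
\alpha_i:=kT_i/\pi\notin\mathbb Q,\qquad \alpha_i^2\in\mathbb Q,\qquad T_ib_i/\pi^2\notin\mathbb Q,\qquad i=1,\dots,N.
\end{equation}
We will work with the norm
\[
\norm g_\kappa^2=\int_0^1\Big(|g|^2+d^3\big(|g'|^2+\kappa^2|g|^2\big)\Big)\,ds+|g(0)|^2+|g(1)|^2 .
\]

\begin{proposition}\label{prop:ode}
Let $P$ be regular and assume \eqref{arith}. There are $j_0$ and $C$ such that, for $\kappa=jk$ with $j\ge j_0$ an integer and for all $g\in H^1(0,1)$,
\[
\norm g_\kappa\le C\sup\big\{|h_\kappa(g,v)|:\ v\in H^1(0,1),\ \norm v_\kappa\le1\big\}.
\]
\end{proposition}
\begin{proof}
We claim that $\liminf_{j\to\infty}|W(jk)|>0$ for each band. Otherwise, by \eqref{wronsk}, along a subsequence there are integers $n_j$ with
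\[
j\alpha-n_j-\nu=-\frac{b}{\pi kj}+o(1/j).
\]
Then $(j\alpha)^2-(n_j+\nu)^2\to-2Tb/\pi^2$. The terms of this sequence are rationals with a common denominator, so the limit is rational. This contradicts \eqref{arith}.

We may assume that $g$ is real and that $|h_\kappa(g,v)|\le\norm v_\kappa$ for all $v$. Fix a band $I$ and a smooth cutoff $\zeta$, equal to $1$ near $I$ and supported in the union of $I$ and the intervals of (W3). For $s\in I^\kappa\cap(0,1)$ we use the test function
\[
v_s(s')=\zeta(s')\,g_-(\min\{s,s'\})\,g_+(\max\{s,s'\}).
\]
By (W2) and (W3), $\norm{v_s}_\kappa\le C(|g_-(s)|+|g_+(s)|)$. Integration by parts and (W3) give
\[
h_\kappa(g,v_s)=-W(\kappa)g(s)+O(e^{-c\kappa})\norm g_{L^2}.
\]
Hence $|g|\le C(|g_-|+|g_+|)+Ce^{-c\kappa}\norm g_{L^2}$ on $I^\kappa$. Using (W2) again, we see that $\norm g_{L^2(I^\kappa)}$ and the values of $|g|$ at the walls contained in $I$ are at most $C+Ce^{-c\kappa}\norm g_{L^2}$.

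Next, for a Lipschitz function $\omega$ which vanishes on the bands,
\[
\int_0^1\Big(P|(\omega g)'|^2+\kappa^2(P-1)\omega^2g^2\Big)=\int_0^1P|\omega'|^2g^2+h_\kappa(g,\omega^2g).
\]
We use this with $\omega=\min\{1,\kappa^{2/3}d\}$ and with $\omega=d$. In both cases $\norm{\omega^2g}_\kappa\le C\norm g_\kappa$. The first choice, after division by $\kappa^{4/3}$, gives
\[
\norm g_{L^2}^2\le C\sum_i\norm g_{L^2(I_i^\kappa)}^2+C\norm g_\kappa .
\]
The second gives
\[
\int_0^1\big(d^2|g'|^2+\kappa^2d^3g^2\big)\le C\norm g_{L^2}^2+C\norm g_\kappa .
\]
This also controls $g$ at a subsonic wall, because $d>0$ there. Altogether
\[
\norm g_\kappa^2\le C+C\norm g_\kappa+Ce^{-c\kappa}\norm g_\kappa^2,
\]
and the result follows for large $j$.
\end{proof}

\begin{proposition}\label{prop:profile}
Every profile with minimum at most $1$ can be approximated in $C^\infty$ by regular profiles $P$ for which there is $k>0$ with the following properties.
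\begin{itemize}
\item[(a)] Condition \eqref{arith} holds.
\item[(b)] The number $k$ is an eigenvalue, with eigenfunction $\varphi$, and $jk$ is not an eigenvalue for any integer $j\ge2$.
\item[(c)] There are smooth $Q_0,\dots,Q_N$, compactly supported in $\{P<1\}\cap(0,1)$, such that the profiles $P_\mu=P+\sum_{l=0}^N\mu_lQ_l$ satisfy
\[
\frac{\partial T_i}{\partial\mu_l}\Big|_{\mu=0}=\delta_{il}\quad(1\le i\le N,\ 0\le l\le N),\qquad \int_0^1Q_0\,(\varphi'^2+k^2\varphi^2)\ne0 .
\]
\end{itemize}
Near $s=0$ and $s=1$, the profile $P$ is a constant multiple of the original one.
\end{proposition}
\begin{proof}
By Sard's theorem, multiplication by a suitable constant slightly below $1$ makes the profile regular and not identically $1/2$. In each band we can then fix a closed interval $J_i$, away from its ends, on which $P\ne1/2$. All further perturbations will be small and supported in the interiors of the $J_i$.

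Under such perturbations, (W1) and an integration by parts give
\[
b_i=\mathrm{const}-\frac12\int_{J_i}\mathcal V\,d\sigma=\mathrm{const}+\int_{J_i}a(P)P'^2\,ds,\qquad a(P)=-\frac{(1-2P)^2}{32\,\beta P^2(1-P)^2}\ne0 .
\]
The variational derivatives of $T_i$ and $b_i$ on $J_i$ are therefore
\begin{equation}\label{grads}
\partial_P\beta(P)\ne0\qquad\mbox{and}\qquad-2a(P)P''-\partial_Pa(P)\,P'^2,
\end{equation}
and they vanish on the other intervals. We may assume that these two functions are linearly independent on $J_i$. Indeed, suppose that the second is $c$ times the first, and perturb $P$ nontrivially in the right half of $J_i$. If they were still proportional, the left half would force the same $c$. Uniqueness for this second order differential equation would then force the perturbation to vanish.

There are arbitrarily large eigenvalues. To see this, consider the solution of $H_\kappa g=0$ with $g(0)=1$ and $g'(0)=0$. Its Pr\"ufer angle at $s=1$ is continuous in $\kappa$, and it tends to infinity by Sturm comparison on $J_1$. An eigenfunction satisfies $\kappa^2\int(1-P)\varphi^2=\int P\varphi'^2>0$. Hence, by the implicit function theorem, each eigenvalue depends smoothly on parameters in $P$, and its variational derivative is a positive multiple of
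\[
e=\varphi'^2+\kappa^2\varphi^2 .
\]
The equation gives $e'=2\kappa^2(1-\beta^2)\varphi\varphi'-2P'\varphi'^2/P$, and $\beta\ne1$ on $J_1$. By the Liouville--Green approximation,
\begin{equation}\label{osc}
\sup_{J_1}|e'|\ge c\,\kappa\sup_{J_1}e\qquad\mbox{for all eigenvalues }\kappa\ge\kappa_0,
\end{equation}
with $c>0$ and $\kappa_0$ uniform over nearby profiles. On the span of the two functions \eqref{grads}, the $C^1$ and $C^0$ norms are equivalent, again uniformly. After increasing $\kappa_0$, it follows from \eqref{osc} that $e|_{J_1}$ is never in that span.

Fix an eigenvalue $k>\kappa_0$. We have shown that the differentials of $k,T_1,b_1,\dots,T_N,b_N$ are linearly independent. These $2N+1$ numbers can thus be moved freely by small perturbations, and we arrange \eqref{arith}. By Proposition \ref{prop:ode}, only finitely many integer multiples of $k$ are eigenvalues. We replace $k$ by the largest of them. This preserves \eqref{arith} and gives (b). The new $k$ still exceeds $\kappa_0$, so the differentials of $k,T_1,\dots,T_N$ are independent, which gives (c).
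\end{proof}

From now on $P$, $k$, $\varphi$ and $P_\mu$ are as in Proposition \ref{prop:profile}, and $A_0=A(0,P)$.

\subsubsection{The normal form}
We need two lemmas. The first is the classical normal form for circle maps (cf.\ \cite{Her}), whose short proof we recall. Circle diffeomorphisms are identified with their lifts.

\begin{lemma}\label{lem:circle}
Let $\alpha$ be a quadratic irrational and $\mathcal R(t)=t+2\pi\alpha$. There is a smooth tame map $f\mapsto(\ell,h)$, defined for circle diffeomorphisms near $\mathcal R$, such that $\ell\in\R$, $h$ is a circle diffeomorphism with $h(0)=0$, and
\[
f=\ell+h\circ\mathcal R\circ h^{-1}.
\]
It sends $\mathcal R+c$ to $(c,\mathrm{id})$ for small constants $c$.
\end{lemma}
\begin{proof}
The derivative of $(\ell,h)\mapsto\ell+h\circ\mathcal R\circ h^{-1}$ in the direction $(\dot\ell,h'g)$ equals $\dot f$ if and only if
\[
g\circ\mathcal R-g=(\dot f\circ h-\dot\ell)/(h'\circ\mathcal R).
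\]
Exactly one $\dot\ell$ gives the right hand side zero mean. Since $|e^{2\pi ij\alpha}-1|\ge c/|j|$ for $j\ne0$, there is then a unique solution with $g(0)=0$, and it is obtained with a fixed loss of derivatives. Now apply (H3) at $(0,\mathrm{id})$.
\end{proof}

\begin{lemma}\label{lem:even}
If $F(t,z,\eta)$ is smooth on $\T\times[0,z_0]\times[-z_0^{3/2},z_0^{3/2}]$ and even in $\eta$, then $F(t,z,z^{3/2})$ is smooth on $\T\times[0,z_0]$, with $C^n$ norm at most $C_n|F|_n$.
\end{lemma}
\begin{proof}
Suppose first that $F=F(\eta)$. Its Taylor polynomial of degree $n-1$ is even, so it contributes a polynomial in $z^3$. The remainder $\tilde F$ satisfies $|\tilde F^{(l)}(\eta)|\le|F|_n|\eta|^{n-l}$ for $l\le n$. The $n$-th derivative of $\tilde F(z^{3/2})$ is a combination of the terms $\tilde F^{(l)}(z^{3/2})z^{3l/2-n}$, and each is bounded by $|F|_nz^{n/2}$. In general, apply this to the functions $\partial_t^i\partial_z^jF(t,z,\cdot)$ and use the chain rule.
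\end{proof}

For a diffeomorphism $\Theta$ of $\Omega$ near the identity, with Jacobian $J$, put
\[
\Theta_*A=(J^{-1}D\Theta\,A\,D\Theta^{T})\circ\Theta^{-1}.
\]
Then $\det\Theta_*A=(\det A)\circ\Theta^{-1}$. Moreover, $\mathcal L_A(g\circ\Theta)$ is obtained from $(\mathcal L_{\Theta_*A}\,g)\circ\Theta$ by multiplying the interior component by $J$ and the boundary component by $\partial_t\Theta^1$.

\begin{proposition}\label{prop:normal}
There is a smooth tame map $A\mapsto\ell(A)\in\R^N$, defined for reversible symmetric matrix fields near $A_0$, with the following properties.
\begin{itemize}
\item[(i)] $\ell_i(A(0,P_\mu))=2k\,\big(T_i(P_\mu)-T_i(P)\big)$.
\item[(ii)] If $\ell(A)=0$, there is a diffeomorphism $\Theta$ of $\Omega$, commuting with $t\mapsto-t$, such that
\begin{equation}\label{nf}
\Theta_*A=q^2(A_0+E),\qquad q>0,\qquad E^{22}=0,\qquad E=0\ \mbox{ on }\ \T\times\textstyle\bigcup_iI_i .
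\end{equation}
\item[(iii)] For $A=A_0$ we have $(\Theta,q,E)=(\mathrm{id},1,0)$. Along any smooth tame family of matrices with $\ell(A)=0$, the triple $(\Theta,q,E)$ is smooth tame.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{Step 1: straightening the sonic lines.} The function $\Delta_0(s)=\det A_0=-k^2P(1-P)$ has a smooth inverse near each sonic point. There we replace $s$ by $s+\zeta(s)\big(\Delta_0^{-1}(\det A)-s\big)$, where $\zeta$ is a cutoff equal to $1$ near that point. After this change, $\det A=\det A_0$ in a fixed neighbourhood of the sonic lines of $A_0$. Next we replace $t$ by the solution $t_1$ of
\[
A^{12}\partial_tt_1+A^{22}\partial_st_1=0,\qquad t_1(t,0)=t,
\]
which makes the matrix diagonal. Both changes are smooth tame and preserve reversibility. We keep the names $A,t,s$. The function
\[
\vartheta=(\det A/\det A_0)^{1/2}A_0^{22}/A^{22}
\]
is smooth, even and close to $1$, and $-A^{11}/A^{22}=k^2\vartheta^2\beta^2$ on the bands.

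\emph{Step 2: the circle map.} Fix a band $[s_-,s_+]$. The characteristics of $A$ are the curves $dt/ds=\pm k\vartheta\beta$. Let $X_\pm(t,s)$ be the value of $t$ at which the one through $(t,s)$ meets $s=s_-$. For $A=A_0$ we have $X_\pm=t\mp k\sigma(s)$.

Suppose that $s_-$ is sonic. Write $z=s-s_-$ and $\beta=z^{1/2}\beta_1(z)$, with $\beta_1$ smooth and positive for small $z\ge0$. Let $\Lambda(t,z,\eta)=w(0)$, where
\[
\frac{dw}{d\tau}=2k\eta\,\tau^2\beta_1(z\tau^2)\,\vartheta(w,s_-+z\tau^2),\qquad w(1)=t .
\]
Then $\Lambda$ is smooth, it is a smooth tame function of $A$, and
\begin{equation}\label{feet}
X_\pm(t,s)=\Lambda(t,z,\pm z^{3/2}).
\end{equation}
The same description holds near a sonic end $s_+$. Elsewhere the characteristic equation has smooth coefficients. Consequently
\[
f=X_-(\cdot,s_+)\circ X_+(\cdot,s_+)^{-1}
\]
is a circle diffeomorphism which is smooth tame in $A$. For $A(0,P_\mu)$ it is the rotation by $2kT_i(P_\mu)$. Lemma \ref{lem:circle}, with $\alpha=\alpha_i$, defines $\ell_i(A)$ and $h$, and (i) follows.

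\emph{Step 3: the change of variables on a band.} Assume that $\ell_i(A)=0$. Since $\vartheta$ is even, $X_-(t,s)=-X_+(-t,s)$, and so $-f(-t)=f^{-1}(t)$. Hence $-h(-t)$ also conjugates $\mathcal R$ to $f$. A conjugacy to an irrational rotation is determined by its value at $0$, so $h$ is odd. We define $(\tilde t,\tilde s)$ by
\begin{equation}\label{newcoord}
\tilde t\mp k\sigma(\tilde s)=Z_\pm:=h^{-1}\circ X_\pm .
\end{equation}
We have $Z_-=Z_+$ on $s=s_-$. Because $f\circ h=h\circ\mathcal R$, we have $Z_-=Z_++2kT_i$ on $s=s_+$. Thus $\tilde s=s$ at both ends. Also $\tilde t$ is odd and $\tilde s$ is even.

Away from the sonic ends $\sigma$ is a smooth coordinate, so $(\tilde t,\tilde s)$ is smooth there, and smooth tame in $A$. Near a sonic end $s_-$, write $h^{-1}\circ\Lambda=\Lambda_0-\eta\Lambda_1$ with $\Lambda_0,\Lambda_1$ smooth and even in $\eta$. For $A=A_0$ we have $\Lambda_1=k\sigma/z^{3/2}>0$, so $\Lambda_1>0$ for nearby $A$. By \eqref{feet} and \eqref{newcoord},
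\[
\tilde t=\Lambda_0(t,z,z^{3/2}),\qquad \sigma(\tilde s)^{2/3}=z\,\big(\Lambda_1(t,z,z^{3/2})/k\big)^{2/3}.
\]
Since $\sigma^{2/3}$ is a smooth coordinate near $s_-$, Lemma \ref{lem:even} shows that $(\tilde t,\tilde s)$ is smooth, and smooth tame in $A$, up to $s_-$.

Near a sonic end $s_+$, let $X'_\pm$ be the values of $t$ at which the characteristics meet $s=s_+$, and let $h_+=Z_+(\cdot,s_+)$. Then $Z_+=h_+\circ X'_+$ and $Z_-=h_+\circ X'_-+2kT_i$. The same argument applies, with $T_i-\sigma$ in place of $\sigma$.

\emph{Step 4: extension.} We extend $(\tilde t-t,\tilde s-s)$ across the sonic lines by Seeley's operator in the variable $s$, and cut it off near them. This gives a diffeomorphism of $\Omega$ close to the identity, which preserves the bands and commutes with $t\mapsto-t$. Let $\Theta$ be its composition with the changes of Step 1.

Inside a band the covectors $dZ_\pm$ are null for the matrix of Step 1. By \eqref{newcoord}, $\Theta_*A$ and $A_0$ therefore have the same two independent null covectors, so they are proportional there. Setting $q^2=(\Theta_*A)^{22}/A_0^{22}$ on all of $\Omega$, we obtain \eqref{nf}. Statement (iii) follows from the construction and (H1).
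\end{proof}

\subsubsection{The model problem}
By Proposition \ref{prop:profile}(b), the kernel of $\mathcal L_{A_0}$ is spanned by $1$, $\varphi\cos t$ and $\varphi\sin t$. Let $\Pi$ be the $L^2(\Omega)$ projection onto it. Consider triples $K=(E,V,\lambda)$, where $E$ is a smooth symmetric matrix as in \eqref{nf}, $V\in C^\infty(\Omega)$ and $\lambda\in C^\infty(\partial\Omega)$. Put
\[
\mathcal M_Kw=\Big(\dv\big((A_0+E)\nabla w\big)-Vw+\Pi w,\ \ \big(((A_0+E)\nabla w)_2-\lambda w\big)\big|_{\partial\Omega}\Big).
\]
A direct computation shows that
\begin{equation}\label{liouville}
\mathcal L_{q^2(A_0+E)}(w/q)=q\,\big(\mathcal M_Kw-(\Pi w,0)\big)
\end{equation}
when $V=q^{-1}\dv((A_0+E)\nabla q)$ and $\lambda=q^{-1}((A_0+E)\nabla q)_2$.

\begin{proposition}\label{prop:model}
For $K$ near $0$, the map $\mathcal M_K:C^\infty(\Omega)\to C^\infty(\Omega)\times C^\infty(\partial\Omega)$ is invertible, and the family of inverses is smooth tame. If $E$ is reversible and $V,\lambda$ are even, the inverse preserves oddness.
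\end{proposition}
\begin{proof}
Let $\mathcal H=L^2(\Omega)\times L^2(\Omega)^2\times L^2(\partial\Omega)$ and $\iota w=(w,\,d^{3/2}\nabla w,\,w|_{\partial\Omega})$. For $F\in\mathcal H$ consider the problem
\begin{equation}\label{weak}
\int_\Omega\big(A_0\nabla w\cdot\nabla v-v\,\Pi w\big)=\langle F,\iota v\rangle_{\mathcal H},
\end{equation}
where $v$ runs over trigonometric polynomials in $t$ with coefficients in $H^1(0,1)$. It decouples into one problem for each Fourier coefficient of $w$. Each of these is Fredholm of index zero with trivial kernel, so it has a unique solution in $H^1(0,1)$. Proposition \ref{prop:ode} gives a uniform bound for all but finitely many modes. By Parseval's identity, $\mathcal SF=\iota w$ defines a bounded operator on $\mathcal H$, which commutes with translations in $t$.

Let $\mathsf n=-1$ on $s=0$ and $\mathsf n=1$ on $s=1$. The weak form of $\mathcal M_Kw=f=(f_1,f_2)$ is \eqref{weak} with
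\[
F=F_0-\mathcal W\iota w,\qquad F_0=(-f_1,0,\mathsf nf_2),
\]
where $\mathcal W$ multiplies the three components by $V$, $d^{-3}E$ and $-\mathsf n\lambda$. We set $d^{-3}E=0$ on the bands. Since $E$ is smooth and vanishes on the bands, Taylor's formula gives $|\partial_t^nE|\le Cd^3|E|_{n+3}$. Hence $\norm{\mathcal W\mathcal S}\le1/2$ when $|K|_3$ is small. Then
\[
F=(I+\mathcal W\mathcal S)^{-1}F_0
\]
yields a weak solution. The same formula shows that smooth solutions are unique.

The translates of $\mathcal W$ in $t$ form a smooth curve of bounded operators, whose $n$-th derivative has norm at most $C|K|_{n+3}$. Thus $F$ and $\iota w$ have $t$-derivatives of all orders in $\mathcal H$, and
\[
\norm{\partial_t^nF}\le C_n\Big(|f|_n+\sum_{l<n}|K|_{n-l+3}\,\|\partial_t^lF\|\Big).
\]
Induction and interpolation give
\begin{equation}\label{tang}
\norm{\partial_t^n\iota w}_{\mathcal H}\le C_n\big(|f|_n+|K|_{n+3}|f|_0\big).
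\end{equation}

For the derivatives in $s$, let $\Psi=-Pw_s+E^{12}w_t$. The weak formulation says, for each Fourier coefficient, that
\[
\partial_s\Psi=f_1+Vw-\Pi w-\partial_t\big((A_0^{11}+E^{11})w_t+E^{12}w_s\big),\qquad \Psi|_{\partial\Omega}=\lambda w+f_2 .
\]
Since $|\partial_t^nE|=O(d^3)$, estimate \eqref{tang} controls all $t$-derivatives of both right hand sides in $L^2$. Integrating in $s$, we control $\partial_t^n\Psi$ and hence $\partial_t^nw_s$ in $L^2$. By the one dimensional Sobolev inequality in each variable, $\partial_t^nw$, $\partial_t^n\Psi$ and $\partial_t^nw_s$ are continuous, and they obey tame bounds with a fixed loss of derivatives.

Finally, the equation expresses $w_{ss}$ through $f_1$, $\Pi w$ and derivatives of $w$ of order at most two which contain at most one $\partial_s$. We differentiate this identity and argue by induction, first on the total order and then on the number of $s$-derivatives. With the usual product estimates, we find that $w$ is smooth and
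\[
|w|_n\le C_n\big(|f|_{n+n_0}+|K|_{n+n_0}|f|_{n_0}\big)
\]
for a fixed $n_0$, as long as $|K|_{n_0}$ is small. This estimate and the resolvent identity show that the family of inverses is continuous, so (H2) applies. The statement on parity follows from uniqueness.
\end{proof}

\subsection{The Nash--Moser argument and construction of the solution}
Let $v_0=\varphi(s)\sin t$, with $\varphi$ normalized so that $\int_\Omega v_0^2=1$.

\begin{lemma}\label{lem:branch}
There is a smooth curve $\varepsilon\mapsto(v_\varepsilon,\mu(\varepsilon))\in C^\infty(\Omega)\times\R^{N+1}$, which equals $(v_0,0)$ at $\varepsilon=0$, such that $\mathcal P(\varepsilon v_\varepsilon,P_{\mu(\varepsilon)})=0$ for small $\varepsilon$.
\end{lemma}
\begin{proof}
Let $\mathcal X$ and $\mathcal Y$ be the spaces of odd elements of $C^\infty(\Omega)$ and of $C^\infty(\Omega)\times C^\infty(\partial\Omega)$. By Propositions \ref{prop:normal}(i) and \ref{prop:profile}(c), the Jacobian of $\ell(A(\chi,P_\mu))$ with respect to $(\mu_1,\dots,\mu_N)$ is $2k$ times the identity at $(\chi,\mu)=(0,0)$. Its derivative with respect to $\mu_0$ vanishes there. We apply (H3) to the map
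\[
(\chi,\mu)\mapsto\big(\chi,\mu_0,\ell(A(\chi,P_\mu))\big)
\]
on $\mathcal X\times\R^{N+1}$, whose derivative is triangular. This solves $\ell=0$ for $\mu_1,\dots,\mu_N$ as smooth tame functions of $(\chi,\mu_0)$. Denote the resulting profile by $P[\chi,\mu_0]$. Then
\begin{equation}\label{tuned}
\ell\big(A(\chi,P[\chi,\mu_0])\big)=0,\qquad P[0,\mu_0]=P+\mu_0Q_0+O(\mu_0^2).
\end{equation}

As in \cite{CR}, we divide by the amplitude. Near $\mathbf z_0=(v_0,0,0)\in\mathcal X\times\R^2$ define
\[
\mathcal F(v,\mu_0,\varepsilon)=\Big(\varepsilon^{-1}\mathcal P\big(\varepsilon v,P[\varepsilon v,\mu_0]\big),\ \int_\Omega vv_0,\ \varepsilon\Big)\in\mathcal Y\times\R^2 .
\]
Since $\mathcal P(0,\cdot)=0$, Taylor's formula shows that $\mathcal F$ is smooth tame across $\varepsilon=0$. Moreover $\mathcal F(\mathbf z_0)=(0,1,0)$.

The profile varies in a finite dimensional space. Hence, up to an operator of finite rank, $D\mathcal F(\mathbf z)$ is the direct sum of $\mathrm{id}_{\R^2}$ and $\mathcal L_A$, where $A=A(\varepsilon v,P[\varepsilon v,\mu_0])$. By \eqref{tuned}, Proposition \ref{prop:normal} applies to $A$. Together with \eqref{liouville} and Proposition \ref{prop:model}, it allows us to write
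\[
D\mathcal F(\mathbf z)=\mathcal B(\mathbf z)+\sum_{i=1}^{n_1}y_i(\mathbf z)\otimes l_i(\mathbf z).
\]
Here $\mathcal B$ is invertible with a smooth tame family of inverses, and the vectors $y_i$ and the linear functionals $l_i$ are smooth tame in $\mathbf z$. Such an operator is invertible if and only if it is injective, and if and only if the matrix $\Gamma_{ij}=\delta_{ij}+l_i(\mathcal B^{-1}y_j)$ is invertible. In that case
\[
(D\mathcal F)^{-1}=\mathcal B^{-1}-\sum_{i,j}(\Gamma^{-1})_{ij}\,(\mathcal B^{-1}y_i)\otimes(l_j\circ\mathcal B^{-1}).
\]
As $\Gamma$ is continuous in $\mathbf z$, the hypothesis of (H3) holds near $\mathbf z_0$ provided that $D\mathcal F(\mathbf z_0)$ is injective.

Let $(\dot v,\dot\mu_0,\dot\varepsilon)$ be in its kernel. Then $\dot\varepsilon=0$ and $\int\dot vv_0=0$. By \eqref{tuned},
\[
\dv(A_0\nabla\dot v)=\dot\mu_0\big(k^2Q_0\,\partial_t^2v_0+\partial_s(Q_0\,\partial_sv_0)\big),\qquad \partial_s\dot v|_{\partial\Omega}=0 .
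\]
Multiplying by $v_0$ and integrating gives $\dot\mu_0\int_0^1Q_0(\varphi'^2+k^2\varphi^2)=0$. Thus $\dot\mu_0=0$ by Proposition \ref{prop:profile}(c). Then $\dot v$ is an odd element of the kernel of $\mathcal L_{A_0}$, hence a multiple of $v_0$, hence zero.

By (H3), $\mathcal F$ has a smooth local inverse, and $\varepsilon\mapsto\mathcal F^{-1}(0,1,\varepsilon)$ gives the required curve.
\end{proof}

\subsection{Proof of Theorem \ref{th:flex}}
The profile $\gamma p_0/(RU^2)$ has minimum at most $1$. By Proposition \ref{prop:profile} we choose $P$ and $k$ with $|U_P-U|_n<\delta/2$. We then apply Lemma \ref{lem:reduce} to the functions $\chi=\varepsilon v_\varepsilon$ and $P_{\mu(\varepsilon)}$ of Lemma \ref{lem:branch}. This gives a periodic solution in a strip of height $H_\varepsilon$. Since \eqref{euler} is invariant under dilations, we rescale it to height one.

As $\varepsilon\to0$ with $k$ fixed, we have $H_\varepsilon\to1$, while $\chi\to0$ and $Y\to s$ in $C^\infty$. Hence \eqref{close} holds for small $\varepsilon$. Along the streamline with label $s$,
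\[
p=p_0\big(1-\gamma k\varepsilon\,\varphi(s)\cos t+O(\varepsilon^2)\big),
\]
so $u\cdot\nabla p\not\equiv0$ for small $\varepsilon\ne0$. By \eqref{flow} we have $p\rho^{-\gamma}=p_0R(s)^{-\gamma}$, which is constant if $R$ is.

Finally, suppose that $R$ and $U$ have smooth even extensions across both walls. By the last assertion of Proposition \ref{prop:profile}, so does $P_{\mu(\varepsilon)}$. Since $G_{22}\ne0$, the equation determines the Taylor series of $\chi$ in $s$ at a wall from the values of $\chi$ and $\chi_s$ there. The equation is invariant under reflection in the wall, because $G$ is even in $\xi_2$. Also $\chi_s=0$ on the wall. Hence that Taylor series is even, and $\chi$ has a smooth even extension. By \eqref{flow}, the even extensions of $\rho,p,u_1$ and the odd extension of $u_2$ are smooth, and they solve \eqref{euler} in $\R^2$. \qed

\section{The classification and sound wave theorems}\label{S:4}
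We now collect the consequences of Theorems \ref{th:rigid} and \ref{th:flex}, first for steady flows and then for the time dependent equations.

\begin{theorem}[Steady flows]\label{th:class}
\leavevmode
\begin{itemize}
\item[(i)] Let $D$ be the plane, the half-plane or the strip, and let $M_*>0$. All smooth solutions of \eqref{euler} with $\sup p<\infty$ and $0<\inf M\le\sup M\le M_*$ are shear flows if and only if $M_*\le1$.
\item[(ii)] Consider a smooth shear flow in the closed strip with $U>0$. If $\max M<1$, every $C^1$ solution sufficiently close to it in the uniform norm is a shear flow. If $\max M\ge1$, it is a $C^\infty$ limit of solutions which are not shear flows.
\end{itemize}
\end{theorem}
\begin{proof}
Both rigidity statements follow from Theorem \ref{th:rigid}. The second half of (ii) is Theorem \ref{th:flex}. For $M_*>1$, apply Theorem \ref{th:flex} to a uniform flow with $M=1$, and restrict the doubly periodic solution to $D$.
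\end{proof}

With $\tau$ denoting time, the isentropic Euler equations are
\begin{equation}\label{unsteady}
\partial_\tau\rho+\dv(\rho v)=0,\qquad \rho\,(\partial_\tau v+v\cdot\nabla v)+\nabla(\rho^\gamma/\gamma)=0 .
\end{equation}
The speed of sound in the state of rest $(\rho,v)=(1,0)$ equals one.

\begin{theorem}[Sound waves of permanent form]\label{th:sound}
For every $c\ge1$, $n\in\mathbb N$ and $\delta>0$ there are smooth doubly periodic functions $\rho_*,v_*$ on $\R^2$ with
\[
|\rho_*-1|_n+|v_*|_n<\delta,\qquad \dv v_*\not\equiv0,
\]
such that $(\rho_*,v_*)(x+c\tau,y)$ solves \eqref{unsteady} for all $\tau\in\R$. This solution is periodic in time and not stationary.
\end{theorem}
\begin{proof}
Apply Theorem \ref{th:flex} with $R=1$, $p_0=1/\gamma$ and $U=c$. The resulting flow in $\R^2$ satisfies $p=\rho^\gamma/\gamma$. Put $\rho_*=\rho$ and $v_*=u-(c,0)$. By Galilean invariance we obtain a solution of \eqref{unsteady}, and $\dv v_*=-u\cdot\nabla p/(\gamma p)\not\equiv0$. If the solution were stationary, $(\rho,u)$ would not depend on $x$. Then $\rho u_2$ would be constant, hence zero by the condition on the walls, and $\dv v_*$ would vanish.
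\end{proof}

\end{document}
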